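\documentclass[reqno,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title[Topological rigidity of compact duals]{Topological rigidity of the compact duals of rank two and exceptional bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorems of Hirzebruch--Kodaira and Brieskorn to all Grassmannians of lines and to the two exceptional Hermitian symmetric spaces. A compact K\"ahler manifold homeomorphic to one of these spaces is biholomorphic to it, unless it has even dimension and ample canonical bundle.
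\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $\Omega$ be an irreducible bounded symmetric domain in a complex vector space $V$ of dimension $n$. Let $S$ be its compact dual, the compactification of $V$ to which the Fubini--Study form $\omega_+$ extends. The hyperbolic form $\omega_-$ remembers nothing about $\Omega$ except $n$: by \cite{McDuff}, or by the symplectic duality of Di Scala and Loi \cite{DL}, it is isomorphic to the flat form $\omega_0$ of $V$. The pair $(\omega_0,\omega_-)$, on the contrary, is very rigid. Di Scala, Loi and Roos \cite{DLR} proved that its symmetries are the linear automorphisms of $\Omega$, up to radial rotations. We ask how little structure is needed to recover the complex geometry on the compact side.

For compact quotients of $\Omega$ with $n\geq2$, the topology is enough, up to conjugation, by Siu's theorem \cite{Siu}. For $S$ the corresponding question is classical:
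\begin{quote}
\emph{Is a compact K\"ahler manifold homeomorphic to $S$ biholomorphic to $S$?}
\end{quote}
Hirzebruch and Kodaira \cite{HK} answered it for $\PP^n$, and Brieskorn \cite{Brieskorn} for quadrics. Both had to leave aside manifolds of even dimension with ample canonical bundle; Yau \cite{Yau} later excluded these for $\PP^n$. The few other spaces of coindex at most $3$ can be treated by the classifications of Fujita and Mukai. For general $S$, Hwang and Mok \cite{HM98} proved rigidity under K\"ahler deformation. To our knowledge, no further case of the topological question was known.

Let $\iota$ be the Fano index of $S$, that is, the genus of $\Omega$. Our main result (Theorem \ref{main}) extends the statement of Hirzebruch--Kodaira and Brieskorn to all $S$ with
\begin{equation}\label{high}
2\iota\geq n+3 .
\end{equation}
\emph{A compact K\"ahler manifold $X$ homeomorphic to such a space $S$ is biholomorphic to $S$, unless $n$ is even and $K_X$ is ample.} Condition (\ref{high}) holds for all domains of rank at most two, for both exceptional domains, and for the types $I_{3,3}$, $II_6$, $II_7$. So the Grassmannians $\Gr(2,m+2)$ and the Cayley plane are determined by their topology among Fano manifolds. The $27$-dimensional space of $E_7$ is determined by its topology among all K\"ahler manifolds. We do not settle the case where $K_X$ is ample, which seems to be open even for quadrics, and we do not settle the domains which violate (\ref{high}).

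The topology gives the index of $X$ and the Hilbert polynomial of the ample generator $H$ of $\Pic X$. We want to apply Mok's recognition theorem \cite{Mok} to the variety of tangents to the lines through a general point. The difficulty is that nothing is known about the base locus of $H$, and that there is no family joining $X$ to $S$. So this variety could be reducible, singular, or contained in a hyperplane. We show that it is irreducible and nondegenerate for \emph{every} Fano manifold satisfying (\ref{high}) (Theorem \ref{vmrt}). When $H$ is very ample this is due to Hwang \cite{Hwang}, whose proof relies on Zak's theorem on tangencies. Our proof uses the space of conics through two points, and a relation between its divisor classes which we take from de Jong and Starr \cite{dJS}. We then count quadrics, in the manner of the work of Ionescu and Russo \cite{IR} on embedded manifolds covered by lines.

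Section \ref{S1} collects the known results that we use. Section \ref{S2} extracts numerical invariants from the topology. Section \ref{S3} treats conics and proves Theorem \ref{vmrt}. Section \ref{S4} identifies $X$, first for Grassmannians of lines and then for the remaining types.

\section{Compact duals and lines on Fano manifolds}\label{S1}

\subsection{Compact duals}

We have $\Pic S=\ZZ H$ and $-K_S=\iota H$, and $H$ is very ample. The tangent directions of the lines through a point $o$ form a homogeneous submanifold $C_S\subset\PP(T_oS)$. In rank at least two, it is embedded by a complete linear system. Besides projective spaces and quadrics, the spaces satisfying (\ref{high}) are the following, where $\Sp_k$ denotes the spinor variety $SO(2k)/U(k)$ and $-K_{C_S}=\cO(j)$.
\[
\begin{array}{c|c|c|c|c|c}
\text{type}&S&n&\iota&C_S&j\\ \hline
I_{2,m}\ (m\geq3)&\Gr(2,m+2)&2m&m+2&\PP^1\times\PP^{m-1}&\\
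I_{3,3}&\Gr(3,6)&9&6&\PP^2\times\PP^2&3\\
II_5&\Sp_5&10&8&\Gr(2,5)&5\\
II_6&\Sp_6&15&10&\Gr(2,6)&6\\
II_7&\Sp_7&21&12&\Gr(2,7)&7\\
V&E_6/P_1&16&12&\Sp_5&8\\
VI&E_7/P_7&27&18&E_6/P_1&12
\end{array}
\]
Except in the first row, $\ch_2(S)$ is a multiple of $H^2$. For $\Gr(3,6)$ this follows from the expression of the tangent bundle by the tautological bundles, and in the other rows $b_4(S)=1$.

For every irreducible $S$, the odd cohomology vanishes and the ring $H^*(S,\mathbb{Q})$ has a set of generators with at most one element in each degree.

\subsection{Lines}

Let $X$ be a Fano manifold of dimension $n$, with $\Pic X=\ZZ H$, $-K_X=\iota H$ and $2\iota>n+1$. A \emph{line} (resp.\ \emph{conic}) is a rational curve of $H$-degree $1$ (resp.\ $2$). By Mori's theorem, $X$ is covered by rational curves of anticanonical degree at most $n+1$, hence by lines. Put $p=\iota-2$. There is a dense Zariski open set $X^\circ\subset X$ such that the following holds for $x\in X^\circ$.

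\begin{enumerate}
\item[(L1)] All lines and conics through $x$ are free. The space $\cK_x$ of lines with a marked point over $x$ is a nonempty projective manifold of pure dimension $p$, and the $\cK_x$ form a smooth proper family over $X^\circ$. Each component of $\cK_x$ sweeps out a variety of dimension $p+1$ \cite[II.3, IV.2]{Kollar}. We write $\Gamma_x$ for the union of these varieties.

\item[(L2)] The lines through $x$ are smooth at $x$, and the tangent map $\tau_x:\cK_x\to\PP(T_xX)$ is a finite morphism \cite[Theorems 3.3, 3.4]{Kebekus}. Thus $\psi=\tau_x^*\cO(1)$ is ample and globally generated. The image $\cC_x$ is the \emph{variety of minimal rational tangents}. If $\cK_x$ is irreducible, $\tau_x$ is birational onto $\cC_x$ \cite{HM04}.

\item[(L3)] The linear spans $W_x\subset T_xX$ of the $\cC_x$ form a subbundle $W$ of $TX^\circ$. If $\cK_x$ is irreducible and $W$ is integrable, then $W=TX^\circ$ \cite{HM98,Hwang}.

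\item[(L4)] If $\ch_2(X)=cH^2$, then $c_1(\cK_x)=(c+\frac p2)\psi$ in rational cohomology \cite[Proposition 1.3]{AC}.
\end{enumerate}

Mok's recognition theorem \cite{Mok} gives:
\begin{enumerate}
\item[(L5)] If $\cK_x$ is irreducible and, for general $x$, $\cC_x\subset\PP(T_xX)$ is projectively equivalent to $C_S$ for an irreducible $S$ of rank at least two, then $X\cong S$.
\end{enumerate}

\subsection{Projective varieties}

Let $Z\subset\PP^N$ be irreducible and nondegenerate, of dimension $d$, codimension $c\geq1$ and degree $D$. Let $q(Z)$ be the dimension of the space of quadratic forms vanishing on $Z$.

\begin{enumerate}
\item[(P1)] (Castelnuovo; see \cite{GH}.) A general $\PP^c$ meets $Z$ in $D$ points in general position, and the quadratic forms vanishing on $Z$ restrict injectively to this $\PP^c$. The $D$ points impose at least $\min(D,2c+1)$ conditions on quadrics. In particular $q(Z)\leq\binom{c+1}2$, and equality implies $D=c+1$. If $D\geq2c+3$ and the points impose only $2c+1$ conditions, they lie on a rational normal curve.

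\item[(P2)] (See \cite{EH}.) If $D=c+1$, then $Z$ is normal. It is a quadric, a Veronese surface or a cone over it ($c=3$), or a possibly singular rational normal scroll. If moreover $Z$ is smooth and $d=c+1\geq3$, then $Z$ is the Segre variety $\PP^1\times\PP^{d-1}$.

\item[(P3)] Let $Z$ be smooth. If $2N<3d+4$, the secant variety of $Z$ is $\PP^N$ \cite{Zak}. If $2d\geq N+2$, then $\Pic Z$ is generated by the hyperplane class \cite{Larsen}.
\end{enumerate}

Finally, let $Y$ be a Fano manifold of dimension $d\geq4$ with $-K_Y=j\psi$, where $\psi$ is ample and globally generated.

\begin{enumerate}
\item[(P4)] If $2j>d+2$, then $b_2(Y)=1$ \cite{Wisniewski}. If $j\geq d$, then $Y$ is a projective space or a quadric, and $h^0(\psi)\leq d+2$ \cite{KO}. This characterization holds in all dimensions, without global generation.

\item[(P5)] If $j=d-1$ and $h^0(\psi)\geq d+4$, then $(Y,\psi)$ is $\PP^2\times\PP^2\subset\PP^8$ or a linear section of $\Gr(2,5)\subset\PP^9$. In the latter case $h^0(\psi)=d+4$ \cite{Fujita}.

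\item[(P6)] If $j=d-2$, $d\geq7$ and $h^0(\psi)\geq d+6$, then $(Y,\psi)$ is a linear section of $\Sp_5\subset\PP^{15}$ or of $\Gr(2,6)\subset\PP^{14}$. In these cases $h^0(\psi)$ is $d+6$ and $d+7$ respectively \cite{Mukai}.
\end{enumerate}

\section{Numerical invariants}\label{S2}

The following is the argument of \cite{HK}. It does not use (\ref{high}).

\begin{proposition}\label{num}
Let $X$ be a compact K\"ahler manifold homeomorphic to an irreducible $S$. Then $X$ is projective, $h^{a,b}(X)=0$ for $a\neq b$, and $\Pic X=\ZZ H$ with $H$ ample. Either $-K_X=\iota H$, or $n$ is even and $K_X=\iota H$. In the first case $h^0(X,H)=h^0(S,H)$. Moreover, if $\ch_2(S)=cH^2$, then $\ch_2(X)=cH^2$.
\end{proposition}

\begin{proof}
The quotient of $H^{2a}(X,\mathbb Q)$ by the products of classes of lower degree is a Hodge structure of rank at most one, so it has type $(a,a)$. By induction $h^{a,b}(X)=0$ for $a\neq b$. Hence $X$ is projective, $\Pic X=H^2(X,\ZZ)\cong\ZZ$ and $\chi(\cO_X)=1$.

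A homeomorphism $X\to S$ pulls $H$ back to $\varepsilon H$, with $\varepsilon=\pm1$. It has degree $\varepsilon^n$, because $H^n>0$ on both sides. It preserves rational Pontryagin classes \cite{Novikov}, in particular $p_1=2\ch_2$, and this proves the last assertion. The polynomial
\[
P(t)=\int_Se^{tH}\hat A(S)
\]
has the parity of $n$. Therefore $\int_Xe^{tH}\hat A(X)=\varepsilon^nP(\varepsilon t)=P(t)$.

Since $w_2$ is a topological invariant, $c_1(X)=(\iota+2k)H$ for an integer $k$. The Riemann--Roch theorem gives
\[
\chi(X,tH)=P\left(t+k+\tfrac\iota2\right)=\chi(S,(t+k)H).
\]
In particular $\chi(S,kH)=1$. Now $\chi(S,kH)$ is greater than $1$ for $k>0$, vanishes for $-\iota<k<0$, and equals $(-1)^n\chi(S,(-\iota-k)H)$. So either $k=0$, or $k=-\iota$ and $n$ is even. If $k=0$, Kodaira vanishing gives $h^0(X,H)=h^0(S,H)$.
\end{proof}

\section{Conics through two points}\label{S3}

In this section $X$ is a Fano manifold with $\Pic X=\ZZ H$, $-K_X=\iota H$ and $2\iota\geq n+3$. No assumption is made on the linear system $|H|$.

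\subsection{The space of conics}

Let $\cP\subset X^\circ\times X^\circ$ be the Zariski open set of pairs $(x,y)$ which do not lie on a common line. In particular $x\neq y$. Let $M$ be the part of the space $\overline M_{0,2}(X,2)$ of stable maps which lies over $\cP$. The evaluation map
\[
\ev=(\ev_1,\ev_2):M\to\cP
\]
is projective. By the definition of $\cP$, a point of $M$ is of one of two kinds:
\begin{itemize}
\item a birational map from $\PP^1$ onto a conic;
\item a \emph{chain} of two distinct lines, each carrying one marked point.
\end{itemize}
These maps have no automorphisms. Every component passes through $x$ or $y$, hence is free. So their deformations are unobstructed. It follows that $M$ is smooth of pure dimension $n+2\iota-1$, and that the chains form a smooth divisor $\Delta\subset M$ (see \cite{FP}).

Let $\pi:\mathcal U\to M$ be the universal curve, with sections $\sigma_1,\sigma_2$ and map $f:\mathcal U\to X$. Let $\psi_i$ be the cotangent line along $\sigma_i$.

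\begin{lemma}\label{ample}
On each fibre of $\ev$, the bundles $\psi_1$ and $\psi_2$ restrict to the same ample line bundle $\lambda$, and $\cO(\Delta)$ restricts to $\lambda^{2}$.
\end{lemma}

\begin{proof}
For $\PP^1$ with two marked points, the product of the two cotangent lines is canonically trivial. This gives a section of $\psi_1\otimes\psi_2$ over $M\setminus\Delta$. In the local model of a smoothing of a chain, this section is the smoothing parameter of the node. Hence $\cO(\Delta)\cong\psi_1\otimes\psi_2$.

The bundle $f^*H(-\sigma_1-\sigma_2)$ has degree zero on every component of every fibre of $\pi$, so it is the pull-back of a line bundle $\lambda$ on $M$. Restriction to $\sigma_i$ gives $\lambda\cong\ev_i^*H\otimes\psi_i$. Thus $\psi_1\cong\lambda\cong\psi_2$ on a fibre of $\ev$. On that fibre,
\[
\pi_*\big((f^*H)^2\big)=\pi_*\big((\sigma_1+\sigma_2+\pi^*\lambda)^2\big)=-\lambda-\lambda+4\lambda=2\lambda .
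\]
The left side is the pull-back of an ample class on the Chow variety of $X$. The map from the fibre to the Chow variety is finite, so $\lambda$ is ample.
\end{proof}

\begin{lemma}\label{boundary}
If $\Phi$ is a connected component of a fibre of $\ev$, then $\Phi\cap\Delta$ is nonempty and connected.
\end{lemma}

\begin{proof}
Locally, $\Phi$ is defined by $2n$ equations in a manifold of dimension $n+2\iota-1$. So its irreducible components have dimension at least $2\iota-n-1\geq2$. By Lemma \ref{ample}, each of them meets $\Delta$ in a nonempty connected set.

By Grothendieck's connectedness theorem \cite[Section 3.1]{FOV}, any two components through a point are joined by a sequence of components whose consecutive intersections have dimension at least $2\iota-n-2\geq1$. Each such intersection meets $\Delta$, again by Lemma \ref{ample}.
\end{proof}

\subsection{Connectedness}

We first check that two lines through a point define a point of $\Delta$, apart from one degenerate case.

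\begin{lemma}\label{linear}
Let $u\in X^\circ$. Let $\cK'$, $\cK''$ be components of $\cK_u$, possibly equal, sweeping out $Z'$ and $Z''$. Suppose that $Z'\times Z''$ does not meet $\cP$. Then $\cK'=\cK''$, and $Z'$ is the image of a finite birational map from $\PP^{p+1}$ which pulls $H$ back to $\cO(1)$. This map is immersive over $u$.
\end{lemma}

\begin{proof}
Lying on a common line is a closed condition. So for every $x\in Z'\cap X^\circ$ we have $Z''\subset\Gamma_x$. For dimension reasons $Z''$ is swept out by a component of $\cK_x$, and in particular $x\in Z''$. Hence $Z'=Z''$, and two general points of this variety are joined by a line contained in it.

A family of lines is unsplit. By \cite[Theorem 0.1]{CMSB}, the normalization of $Z'$ is therefore $\PP^{p+1}$, and $H$ pulls back to $\cO(1)$. The point $u$ has a single preimage, and the map is immersive there; otherwise some line would be singular at $u$, contrary to (L2). General members of $\cK'$ and $\cK''$ lift to lines through this preimage. These lines form an irreducible family of dimension $p$, so $\cK'=\cK''$.
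\end{proof}

\begin{proposition}\label{connected}
For $u\in X^\circ$, the manifold $\cK_u$ is connected.
\end{proposition}

\begin{proof}
Let $U\subset X^\circ$ be a ball around $u$. By (L1), the components of $\cK_x$ can be labelled by $1,\dots,r$, continuously in $x\in U$. Put $M_U=\ev_1^{-1}(U)$. Give a chain in $M_U$ the label of its line through the first marked point. This divides $\Delta\cap M_U$ into disjoint closed sets $\Delta_1,\dots,\Delta_r$.

By Lemma \ref{boundary}, each connected component of a fibre of $\ev|_{M_U}$ meets exactly one $\Delta_i$. We give the label $i$ to all its points. The images of the $\Delta_i$ in the Stein factorization of $\ev|_{M_U}$ are closed and disjoint, and they cover it. So the label is a locally constant function on $M_U$.

Suppose $r\geq2$. By Lemma \ref{linear}, there are lines $\ell_1,\ell_2$ through $u$, with labels $1$ and $2$, such that a general pair $(x,y)\in\ell_1\times\ell_2$ lies in $\cP$. Choose $x$ and $y$ close to $u$, and glue the two lines at $u$. The resulting chain has label $1$ when marked by $(x,y)$, and label $2$ when marked by $(y,x)$.

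Deform it slightly to a map $g:\PP^1\to X$ with marked points $a,b$. Then $(g;a,b)$ has label $1$ and $(g;b,a)$ has label $2$. On the chain, $x$ and $y$ are joined through the node by a path lying over $U$. So $a$ and $b$ belong to the same connected component $N$ of $g^{-1}(U)$. The pairs in $N\times N$ which are not mapped into $\cP$ form a proper analytic subset, and its complement is connected. A path from $(a,b)$ to $(b,a)$ in this complement joins the labels $1$ and $2$ in $M_U$. This is a contradiction.
\end{proof}

\subsection{Nondegeneracy}

\begin{lemma}\label{tangent}
If $(g:\PP^1\to X;a,b)$ is a point of $M\setminus\Delta$, then $g$ is tangent to $W$ on $g^{-1}(X^\circ)$.
\end{lemma}

\begin{proof}
The derivative at the first marked point defines a section $s$ of the bundle $\psi_1\otimes\ev_1^*(TX^\circ/W)$ on $M$. Lines are tangent to $W$, so $s$ vanishes on $\Delta$. Hence $s$ comes from a section of
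\[
\psi_1(-\Delta)\otimes\ev_1^*(TX^\circ/W).
\]
By Lemma \ref{ample}, this bundle restricts on each fibre of $\ev$ to a sum of copies of $\lambda^{-1}$. The components of the fibres are projective and of positive dimension, so $s=0$. Finally, $a$ may be replaced by a general point of $\PP^1$.
\end{proof}

\begin{theorem}\label{vmrt}
Let $X$ be a Fano manifold of dimension $n$, with $\Pic X=\ZZ H$, $-K_X=\iota H$ and $2\iota\geq n+3$. For general $x\in X$, the space $\cK_x$ is irreducible, and $\cC_x$ spans $\PP(T_xX)$.
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{connected}. By (L3), it remains to show that the Frobenius tensor $\Lambda^2W\to TX^\circ/W$ vanishes at each $u\in X^\circ$.

If $\Gamma_u\times\Gamma_u$ does not meet $\cP$, Lemma \ref{linear} shows that $W$ has rank $p+1$ and that $\Gamma_u$ is an integral manifold of $W$ near $u$. So the tensor vanishes at $u$.

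Otherwise, two general lines through $u$ can be marked so as to form a point of $\Delta$ with node over $u$. Let $\alpha,\beta\in W_u$ be their tangent vectors. Restrict the universal curve to a disc transversal to $\Delta$ at this point. Near the node we get coordinates $(\xi,\eta)$, in which the fibres are the curves $\xi\eta=t$, and a map
\[
F:(\mathbb C^2,0)\to(X,u),\qquad F_*\partial_\xi=\alpha,\quad F_*\partial_\eta=\beta\quad\text{at }0 .
\]
Let $\theta$ be a holomorphic $1$-form near $u$ which annihilates $W$. By Lemma \ref{tangent}, $F^*\theta$ annihilates the vector field $\xi\partial_\xi-\eta\partial_\eta$. Hence $F^*\theta=h\,\mathrm d(\xi\eta)$ for a holomorphic function $h$. The form $F^*\mathrm d\theta=\mathrm dh\wedge\mathrm d(\xi\eta)$ vanishes at the origin, that is, $\mathrm d\theta(\alpha,\beta)=0$. Such pairs $(\alpha,\beta)$ span $\Lambda^2W_u$, so the Frobenius tensor vanishes at $u$.
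\end{proof}

\begin{example}
For $\PP^a\times\PP^a$ with $H=\cO(1,1)$, we have $2\iota=n+2$. The conics through two general points form a $\PP^1$ containing two chains, and $\cK_x$ has two components. So the argument for Proposition \ref{connected} needs the full strength of (\ref{high}).
\end{example}

\begin{example}
Homogeneous contact manifolds other than projective spaces have $2\iota=n+1$. There $\cC_x$ lies in the contact hyperplane.
\end{example}

\section{Topological rigidity}\label{S4}

\subsection{Counting sections}

We use twice the following remark. Let $X$ be as in Section \ref{S3}, and let $x$ be general. A section of $H$ vanishing to order $2$ at $x$ vanishes on all lines through $x$, so its quadratic term vanishes on $\cC_x$. Hence, \emph{if no nonzero section of $H$ vanishes to order $3$ at $x$}, then
\begin{equation}\label{count}
h^0(X,H)\leq1+n+q(\cC_x).
\end{equation}

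\subsection{Grassmannians of lines}

\begin{theorem}\label{grass}
Let $m\geq3$, and let $X$ be a Fano manifold of dimension $2m$ with $-K_X=(m+2)H$. Suppose that $X$ has the Betti numbers of $\Gr(2,m+2)$. Then
\[
h^0(X,H)\leq\binom{m+2}2,
\]
with equality if and only if $X\cong\Gr(2,m+2)$.
\end{theorem}

\begin{proof}
The index of $X$ is at most $2m+1$, so $H$ generates $\Pic X$, and Section \ref{S3} applies with $p=m$.

We have $b_{2a}(X)=\lfloor a/2\rfloor+1$ for $a\leq m$, and the odd Betti numbers vanish. So the primitive cohomology in degree $2a$ is zero for odd $a$. For even $a$ it has rank one, hence type $(a,a)$. By the Hodge--Riemann relations, the form
\[
\gamma\mapsto\int_X\gamma^2H^2
\]
is positive definite on $H^{2m-2}(X,\mathbb R)$.

For $x\in X^\circ$, the cycle swept out by $\cK_x$ is effective, of dimension $m+1$, with support $\Gamma_x$. Its class $\gamma\neq0$ does not depend on $x$, by (L1). Since $\gamma^2\neq0$, we get $\Gamma_x\cap\Gamma_y\neq\emptyset$ for all $(x,y)\in\cP$. Thus $\ev:M\to\cP$ is surjective. The set $\cP$ is not empty, because $m+1<2m$.

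As $M\setminus\Delta$ is dense in $M$, the irreducible conics through a general point $x$ cover a dense subset of $X$. A section of $H$ vanishing to order $3$ at $x$ vanishes on all of them, so it is zero. Therefore (\ref{count}) holds.

By Theorem \ref{vmrt}, $\cC_x\subset\PP^{2m-1}$ is irreducible and nondegenerate, of codimension $m-1$. By (P1),
\[
h^0(X,H)\leq1+2m+\binom m2=\binom{m+2}2 .
\]
If equality holds, $\cC_x$ has minimal degree, and so it is normal. The finite birational map $\tau_x:\cK_x\to\cC_x$ is then an isomorphism, and $\cC_x$ is smooth. By (P2) it is the Segre variety $\PP^1\times\PP^{m-1}$, and (L5) gives $X\cong\Gr(2,m+2)$. The converse is clear.
\end{proof}

\subsection{The space of lines in the other types}

Let $S$ be one of the spaces in the last six rows of the table, and let $X$ be a Fano manifold homeomorphic to $S$. By Proposition \ref{num}, $X$ has index $\iota$. For general $x$, put $Y=\cK_x$.

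By Theorem \ref{vmrt}, $Y$ is connected and $h^0(Y,\psi)\geq n$. Apply (L4) to both $X$ and $S$; by Proposition \ref{num} the constant $c$ is the same. So $Y$ is a Fano manifold. Its Picard group has no torsion, and we obtain
\begin{equation}\label{Y}
\dim Y=\dim C_S,\qquad-K_Y=j\psi,\qquad h^0(Y,\psi)\geq n,
\end{equation}
with $j$ as in the table.

\begin{proposition}\label{identify}
$(Y,\psi)\cong(C_S,\cO(1))$.
\end{proposition}

For the types $I_{3,3}$ and $II_5$, this follows from (\ref{Y}) and (P5). For the types $II_6$ and $V$, it follows from (\ref{Y}) and (P6). The two remaining types are treated in the next subsection.

\subsection{The types $II_7$ and $VI$}

Put $d=\dim Y$. Then $(d,j)=(10,7)$ or $(16,12)$. In both cases $2j\geq d+3$ and $3j>2d$. By (P4) and the bound $d+1<2j$ for the index, $\Pic Y=\ZZ\psi$. So Section \ref{S3} applies to $(Y,\psi)$. Let $Z\subset\PP(T_yY)=\PP^{d-1}$ be the variety of minimal rational tangents of $Y$ at a general point $y$.

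\begin{lemma}\label{second}
The variety $Z$ is smooth, irreducible and nondegenerate, of dimension $j-2$, and $q(Z)\geq n-1-d$.
\end{lemma}

\begin{proof}
It is irreducible and nondegenerate by Theorem \ref{vmrt}. The system $|\psi|$ defines a finite morphism $Y\to\PP^N$, which is an embedding near $y$. It maps each line through $y$ isomorphically onto a line of $\PP^N$. So such a line is determined by its tangent at $y$. Its normal bundle embeds, as a sheaf, in $\cO(1)^{N-1}$, and therefore has no summand of degree greater than $1$. Thus the tangent map at $y$ is injective and immersive, and $Z$ is smooth.

Since $3j>2d$, (P3) shows that the secant variety of $Z$ is $\PP^{d-1}$. Let $F_k$ be the space of degree $k$ terms at $y$ of the sections of $\psi$ vanishing to order at least $k$. As $y$ is general, the partial derivatives of an element of $F_k$ belong to $F_{k-1}$. This is Cartan's property of fundamental forms \cite{GH79}, obtained by differentiating with respect to $y$.

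The elements of $F_2$ vanish on $Z$. So an element of $F_3$ is singular along $Z$, vanishes on all secant lines, and is zero. Hence $F_k=0$ for all $k\geq3$. The inequality now follows from (\ref{count}), applied to $Y$, and from (\ref{Y}).
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{identify}]
\emph{Type $II_7$.} Here $Z\subset\PP^9$ has dimension $5$ and codimension $4$, and $q(Z)\geq10=\binom52$. By (P1) and (P2), $Z$ is the Segre variety $\PP^1\times\PP^4$. By (L5), $Y\cong\Gr(2,7)$.

\emph{Type $VI$.} Here $Z\subset\PP^{15}$ has dimension $10$ and codimension $5$, and $q(Z)\geq10$. By (P3), $\Pic Z$ is generated by the hyperplane class $h$.

We claim that the degree $D$ of $Z$ is at most $12$. Suppose $D\geq13$. The section of $Z$ by a general $\PP^5$ imposes at most $21-10=11$ conditions on quadrics. By (P1), it lies on a rational normal quintic curve. The quadrics through $Z$ restrict to the full $10$-dimensional system of quadrics through this curve. Their base locus therefore has a component $\Sigma\supset Z$ of dimension $11$ and degree $5$.

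By (P2), $\Sigma$ is a rational normal scroll, swept out by a pencil of spaces $\PP^{10}$. The nondegenerate variety $Z$ lies in none of them, so they cut out moving divisors on $Z$. Each of these divisors lies in a $\PP^{10}$. But $\Pic Z=\ZZ h$, so a nonzero effective divisor contained in a hyperplane is the whole hyperplane section, and it lies in no other hyperplane. This proves the claim.

A general curve section of $Z$ is a smooth nondegenerate curve of degree $D\leq12$ in $\PP^6$. By Castelnuovo's bound \cite{GH}, its genus $g$ satisfies $2g-2\leq D$. Write $-K_Z=eh$. Then $2g-2=(9-e)D$, so $e\geq8$. Since $h^0(Z,h)\geq16$, (P4) and (P5) exclude $e\geq9$. By (P6), $Z$ is $\Sp_5\subset\PP^{15}$. By (L5), $Y\cong E_6/P_1$.

In both types $\psi$ is the ample generator of $\Pic Y$, so it corresponds to $\cO(1)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\Omega$ be an irreducible bounded symmetric domain of dimension $n$ which has rank at most two, or is exceptional, or is of type $I_{3,3}$, $II_6$ or $II_7$. Let $S$ be its compact dual, of index $\iota$, and let $X$ be a compact K\"ahler manifold homeomorphic to $S$. Then either $X$ is biholomorphic to $S$, or $n$ is even and $K_X$ is $\iota$ times the ample generator of $\Pic X$.

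In particular, $X$ is biholomorphic to $S$ if $X$ is Fano, or if $n$ is odd.
\end{theorem}

\begin{proof}
By Proposition \ref{num}, we may assume that $-K_X=\iota H$ and $h^0(X,H)=h^0(S,H)$. Projective spaces and quadrics are then recognized by (P4). For $\Gr(2,m+2)$ with $m\geq3$, equality holds in Theorem \ref{grass}.

In the other cases, Proposition \ref{identify} gives $(\cK_x,\psi)\cong(C_S,\cO(1))$, so that $h^0(\cK_x,\psi)=n$. By Theorem \ref{vmrt}, the image of $\tau_x$ spans $\PP(T_xX)=\PP^{n-1}$. So $\tau_x$ is defined by the complete linear system, and $\cC_x$ is projectively equivalent to $C_S$. By (L5), $X\cong S$.
\end{proof}

\end{document}
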